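\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title[Lattices with the same Siegel theta series]
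{Lattices of Large Rank $n$ are Determined by their Theta Series of Degree $0.95\,n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a positive definite lattice of sufficiently large rank $n$ is
determined up to isometry by its Siegel theta series of degree
$\lceil 0.95\,n\rceil$. Any constant greater than $17/18$ may replace $0.95$,
and no assumption is made on level or integrality. The previous bound for
arbitrary lattices was Kitaoka's $n-1$. We also show that, in this degree,
a non-trivial linear relation among the theta series of a genus involves at
least $e^{cn^2}$ classes.
\end{abstract}

\maketitle

\section{Introduction}

A positive definite lattice of rank $n$ is trivially determined by its Siegel
theta series of degree $n$, and it is an old problem to decide how far this
degree can be lowered. Degree $1$ is enough for $n\le 3$ by a theorem of
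Schiemann \cite{Sch97}, but not for $n\ge4$ (see \cite{Sch90}, \cite{CS}), and
Witt's two lattices of rank $16$ \cite{Witt} have the same theta series up to
degree $3$ \cite{Kn67}. In 1976, Kitaoka \cite{Kit} proved that degree $n-1$
separates the classes of a genus. As far as we know, this is still the best
bound valid for all lattices of any rank $n\ge 4$. More is known for special
genera. B\"ocherer \cite{Bo} described the linear relations among theta series
of even unimodular lattices by means of standard $L$-functions, and M\"uller
\cite{Mu} recently deduced that there are none in degree $3n/4$, assuming the
outstanding cases of the weighted fundamental lemma. No such independence
theorem holds in general, because the spinor genera in a genus have the same
average theta series in all degrees $\le n-3$ \cite{Kn61}.

In this paper we show that Kitaoka's bound is not asymptotically sharp: if
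$\lambda>17/18$ and $n$ is large, then every lattice of rank $n$ is determined
by its theta series of any degree $g\ge\lambda n$ (Theorem \ref{T:main}). The
result is unconditional. We allow linear relations to exist, and prove that each
of them is spread over at least $e^{cn^2}$ classes (Theorem \ref{T:relations}
and Corollary \ref{C:span}). We do not determine the least degree that suffices,
and we have no reason to think that $17/18$ is optimal.

Gauss sums reduce the problem to a single genus (Section \ref{S:genus}). There
the Siegel--Weil formula shows that a relation is a sum of pieces of two kinds
(Section \ref{S:theta}). A piece of the first kind is annihilated by an explicit
local operator at one prime, and a piece of the second kind is very far from
tempered. We prove that neither kind can concentrate on one class (Sections
\ref{S:local} and \ref{S:singular}). In both cases the reason is that certain
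large families of lattices contain few members of any given class (Section
\ref{S:class}).

\section{Notation and terminology}

We shall use the following notation.

\begin{itemize}
\item[$(\ ,\ )$ :] The symmetric bilinear form of a lattice or quadratic space.
\item[$L^\sharp$ :] The dual lattice of $L$.
\item[$\Or(L)$ :] The isometry group of $L$.
\item[$\A,\ \A_f$ :] The adeles and the finite adeles of $\Q$.
\item[$\psi_p$ :] A character of $\Q_p$ with kernel $\Z_p$.
\end{itemize}

A lattice over $\Z$ is a free module of finite rank with a positive definite
real valued form. For $X=(x_1,\dots,x_g)\in L^g$ we write $(X,X)$ for the Gram
matrix $((x_i,x_j))$. The {\em theta series of degree $g$} of $L$ is
\[
\theta^{(g)}_L(Z)=\sum_{X\in L^g}e^{\pi i\tr((X,X)Z)},
\]
where $Z$ lies in the Siegel upper half space. Knowing it is the same as knowing
the representation numbers $|\{X\in L^g:(X,X)=T\}|$ for all $T$. A linear
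relation among theta series of degree $g$ holds in all smaller degrees, as one
sees by bordering $T$ with zeros.

\begin{definition}
Two lattices $L$ and $L'$ are {\em $g$-isospectral} if
$\theta_L^{(g)}=\theta_{L'}^{(g)}$.
\end{definition}

Let $M$ be a non-degenerate lattice over $\Z_p$. It has a Jordan splitting
$M=\perp_a M_a$ with $M_a^\sharp=p^{-a}M_a$, and each $M_a$ is an orthogonal
sum of lattices of rank at most $2$ \cite[\S91]{OM}. The {\em scales} of $M$ are
the integers $a$, counted with multiplicity $\rank M_a$. They are the valuations
of the elementary divisors of a Gram matrix. We put
\begin{equation}\label{E:Lambda}
\Lambda(M)=\sum_{i\in\Z}\bigl(p^{-i}M\cap p^iM^\sharp\bigr)
=\ \perp_a\,p^{-\lfloor a/2\rfloor}M_a .
\end{equation}
This is a variant of Watson's transformations \cite{Wat}. The first expression
shows that $\Lambda$ commutes with isometries and orthogonal sums. The second
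shows that $\Lambda(M)$ has scales in $\{0,1\}$ and that
$\Lambda(M)^\sharp=\ \perp_a p^{-\lceil a/2\rceil}M_a$.

\section{The genus}\label{S:genus}

We begin with a reduction that goes back to Wolpert \cite{Wol}.

\begin{lemma}\label{L:integral}
If there is a pair of non-isometric $g$-isospectral lattices of rank $n$, then
there is such a pair of integral lattices.
\end{lemma}

\begin{proof}
Let $Q,Q'$ be the Gram matrices. There is a permutation $X\mapsto X'$ of the
integral $n\times g$ matrices such that ${}^tXQX={}^tX'Q'X'$ for all $X$. These
are linear equations in $(Q,Q')$ with integer coefficients, so their rational
solutions are dense in their real solutions. Since $\GL_n(\Z)$ acts properly on
positive definite matrices, inequivalence is an open condition. Take a rational
solution near $(Q,Q')$ and clear denominators.
\end{proof}

Next we read off the local classes from averages of characters. This is the
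method of Conway \cite{Con} and of Bureau and Morales \cite[Theorem 4.1]{BM}.
Using degree $2$ disposes of the prime $2$.

\begin{proposition}\label{P:genus}
Two $2$-isospectral integral lattices of rank $n$ lie in the same genus.
\end{proposition}

\begin{proof}
For a symmetric $j\times j$ matrix $Z$ over $\Q_p$, put
\[
\Gamma_L(Z)=\int_{L_p^j}\psi_p\bigl(\tr((X,X)Z)\bigr)\,dX ,
\]
with $dX$ of total mass $1$. The integrand is periodic modulo a power of $p$, so
$\Gamma_L(Z)$ is the limit as $t\to\infty$ of its average over the $X\in L^j$
with $\tr (X,X)\le t$. Hence $\Gamma_L(Z)=\Gamma_{L'}(Z)$ for $j\le2$. Now
$\Gamma_L(Z)$ depends only on the $\GL_j(\Z_p)$-congruence class of $Z$ and is
multiplicative on block sums, and every $Z$ is congruent to a sum of blocks of
size at most $2$. So the equality holds for $j=n$.

By Fourier inversion, $(X,X)$ has the same distribution on $L_p^n$ as on
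${L'_p}^n$. Comparing supports, we see that each of $L_p$ and $L_p'$ represents
the other. Hence they are isometric.
\end{proof}

\section{The class functions}\label{S:class}

From here to the end of Section \ref{S:theta} we fix positive integers $n,\mu,m$
and $g$ such that
\begin{equation}\label{E:param}
8\mid n,\qquad 2\mid\mu,\qquad 9\mu+2\le n,\qquad g=n-\frac\mu2+m\le n-2 .
\end{equation}
In particular $n\ge56$ and $g>17n/18$. Let $V$ be $\Q^n$ with its standard form.
It contains $E_8^{n/8}$, so it is hyperbolic over every $\Q_p$. Let $L$ be any
lattice of rank $n$ in $V$, and put $G=\Or(V)$ and $K=\prod_p\Or(L_p)$. The genus
of $L$ consists of the lattices $xL$ with $x\in G(\A_f)$.

Let $\cA$ be the space of locally constant functions on
$G(\Q)\backslash G(\A_f)$, which we also regard as $G(\R)$-invariant automorphic
forms. It is a direct sum of irreducible unitary representations of $G(\A_f)$.
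Writing $\varphi(xL)=\varphi(x)$, we identify $\cH=\cA^K$ with the space of
functions on the classes $[N]$ of the genus. For $\varphi\in\cH$ we put
\[
\|\varphi\|^2=\sum_{[N]}\frac{|\varphi(N)|^2}{|\Or(N)|},\qquad
\theta(\varphi)=\sum_{[N]}\frac{\varphi(N)}{|\Or(N)|}\,\theta_N^{(g)} .
\]
This norm is a constant multiple of the $L^2$ norm.

\begin{definition}
A subspace $W\subset\cH$ is {\em $\varepsilon$-flat} if
$|\varphi(N)|\le\varepsilon\|\varphi\|$ for all $\varphi\in W$ and all $N$ in
the genus.
\end{definition}

We aim to show that $\ker\theta$ is $\varepsilon$-flat for a very small
$\varepsilon$.

\begin{lemma}\label{L:sum}
Suppose that each $W_i$ is $\varepsilon_i$-flat and that the orthogonal
projections $P_i$ onto the $W_i$ commute. Then $\sum W_i$ is
$(\sum\varepsilon_i^2)^{1/2}$-flat.
\end{lemma}

\begin{proof}
Define $e_N\in\cH$ by $\varphi(N)=\langle\varphi,e_N\rangle$. The range of an
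orthogonal projection $P$ is $\varepsilon$-flat if and only if
$\langle Pe_N,e_N\rangle\le\varepsilon^2$ for all $N$. The projection onto
$\sum W_i$ is $1-\prod(1-P_i)$, which is at most $\sum P_i$.
\end{proof}

The next lemma uses the polynomial argument of Delsarte, Goethals and Seidel
\cite{DGS}. What matters is that the bound depends on no lattice and is only
$e^{O(n\log n)}$. For an integer $b\ge1$ put
\[
C_b=(n^2+1)^{2bn}.
\]

\begin{lemma}\label{L:trace}
Let $\mathcal N$ be a set of lattices in $V$ such that $bN\subset N'$ for all
$N,N'\in\mathcal N$. For any lattice $M$, there are at most $C_b$ elements
$\gamma\in G(\Q)$ with $\gamma M\in\mathcal N$. In particular
$|\Or(M)|\le C_1$. If $\mathcal N$ is contained in the genus of $L$, then
\begin{equation}\label{E:family}
\sum_{N\in\mathcal N}|\varphi(N)|^2\le C_b\|\varphi\|^2\qquad(\varphi\in\cH).
\end{equation}
\end{lemma}

\begin{proof}
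Let $\gamma\ne\gamma'$ be two such elements. Then $b\gamma^{-1}\gamma'$ maps $M$
into itself, so $\tr(\gamma^{-1}\gamma')\in b^{-1}\Z$. As the form is definite,
this trace lies in $[-n,n)$. So the polynomial
\[
Y\longmapsto\prod_{j=-bn}^{bn-1}\bigl(\tr(\gamma^{-1}Y)-j/b\bigr)
\]
on $n\times n$ matrices vanishes at $\gamma'$ and not at $\gamma$. These
polynomials are therefore linearly independent. They have degree $2bn$ in $n^2$
variables, so their number is at most $C_b$. Thus $\mathcal N$ has at most
$C_b/|\Or(M)|$ members in the class of $M$, which gives \eqref{E:family}.
\end{proof}

\section{The local operators}\label{S:local}

Fix a prime $p$. Until Proposition \ref{P:local} we write $V$, $L$ and $K$ for
$V_p$, $L_p$ and $\Or(L_p)$. Let $\cG$ be the set of lattices in $V$ isometric to
$L$, and normalize Haar measure on $V$ so that they have volume $1$.

Let $w\ge0$ be the least integer such that some $w+1$ consecutive integers
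contain at least $\mu$ of the scales of $L$. Multiplying the form by a power of
$p$ changes neither $K$ nor $\cG$, so in this section we may assume that these
integers are $0,\dots,w$. Write
\[
L=L_-\perp L_0\perp L_+ .
\]
Here $L_-$ is the sum of the Jordan components of negative scale. The lattice
$L_0$ consists of the components of scale $0,\dots,w-1$ and enough of the
component of scale $w$ to make its rank $\mu$ or $\mu+1$. The scales of $L_+$
are at least $w$. Put
\[
L_1=L_-\perp\Lambda(L_0)\perp L_+,\qquad
\cL=\{N\in\cG: L_-\subset N\subset L_1\}.
\]
Only finitely many members of $\cG$ lie in $L_1$, since they all have the same
index. If $w\le1$, then $L_1=L$ and $\cL=\{L\}$.

\begin{lemma}\label{L:split}
Let $N$ have scales $a_1\le a_2\le\cdots$, and let $M\subset N$ be a sublattice
of rank $j$ whose determinant has valuation $a_1+\dots+a_j$. Then
$N=M\perp M'$, where $M'$ has scales $a_{j+1},a_{j+2},\dots$.
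\end{lemma}

\begin{proof}
Every $j\times j$ determinant $\det((x_i,y_k))$ with $x_i,y_k\in N$ has
valuation at least $a_1+\dots+a_j$. By Cramer's rule, the orthogonal projection
onto $\Q_pM$ maps $N$ into $M$. So $M$ splits $N$, and its scales must be the
$j$ smallest.
\end{proof}

\begin{lemma}\label{L:shape}
Every $N\in\cL$ has the form $L_-\perp N_0\perp L_+$, where
$N_0\subset\Lambda(L_0)$ and $N_0$ has the same scales as $L_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:split} we have $N=L_-\perp N'$, with
$N'\subset\Lambda(L_0)\perp L_+$. Then $L_+^\sharp\subset{N'}^\sharp$, and the
scales of $L_+^\sharp$ are the smallest scales of ${N'}^\sharp$. Apply the lemma
again and take duals.
\end{proof}

For $N\in\cG$ put $k(N)=[N:N\cap L]$. This is also $[N+L:L]$ and $[L:N\cap L]$.

\begin{proposition}\label{P:test}
There is a real, locally constant, compactly supported function $f$ on $V^g$ such
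that the function
\[
R(N)=\int_{N^g}f\qquad(N\in\cG)
\]
has the following properties: $R(L)=1$, $|R|\le1$, and if $N\ne L$ and
$R(N)\ne0$, then $N\in\cL$ and $k(N)>p^m$.
\end{proposition}

\begin{proof}
For a lattice $M$ of full rank and $j\ge1$, let
$f_{M,j}=(p^j\mathbf 1_M-\mathbf 1_{p^{-1}M})/(p^j-1)$. Let $d=d(N,M)$ be the
dimension over $\F_p$ of $(N\cap p^{-1}M)/(N\cap M)$. It is zero if and only if
$N\subset M$. We have
\[
D_{M,t}(N):=\prod_{j=1}^t\int_Nf_{M,j}
=\prod_{j=1}^t\frac{p^j-p^{d}}{(p^j-1)\,[N:N\cap M]} .
\]
This is $1$ if $d=0$ and $0$ if $1\le d\le t$. If $d>t$ its absolute value is at
most $1$, because $[N:N\cap M]\ge p^d$.

Let $x_1,\dots,x_s$ be a basis of $L_-$. Choose $l\ge 0$ so large that
\begin{enumerate}
\item the Gram determinant of any vectors $x_i'\in x_i+p^lL$ has the same
valuation as that of the $x_i$;
\item every $N\in\cG$ contained in $L_1$ contains $p^lL$.
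\end{enumerate}
Let $f_i$ be $p^{ln}$ times the characteristic function of $x_i+p^lL$, and put
$t=n-s-\mu/2$. We take for $f$ the tensor product of the $s+t+m=g$ functions
\[
f_1,\dots,f_s,\qquad f_{L_1,1},\dots,f_{L_1,t},\qquad f_{L,1},\dots,f_{L,m}.
\]

Suppose that $R(N)\ne0$. Then $N$ contains vectors $x_i'$ as in (1). By Lemma
\ref{L:split} they span a lattice $M$ that splits both $N$ and $L_1$, say
$N=M\perp N'$ and $L_1=M\perp L_1'$. Here $N'$ and $L_1'$ are integral lattices
of rank $n-s$, and at least $\mu$ scales of $L_1'$ are $0$ or $1$. Let
$d=d(N,L_1)=d(N',L_1')$. There is a basis of $L_1'$ whose first $d$ vectors lie
in $pN'$. In this basis, the Gram matrix of $L_1'$ modulo $p^2$ has a zero block
of size $d$ in the upper left corner. Its column space is then contained in the
$\Z/p^2$-module generated by its last $n-s-d$ columns and the last $n-s-d$ unit
vectors. But the column space needs at least $\mu$ generators. Hence
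$\mu\le2(n-s-d)$, that is, $d\le t$.

Since $D_{L_1,t}(N)\ne0$, it follows that $d=0$ and $N\subset L_1$. By (2) we get
$x_i\in N$ and $\int_Nf_i=1$. So $N\in\cL$ and $R(N)=D_{L,m}(N)$. If $N\ne L$,
this forces $d(N,L)>m$ and so $k(N)>p^m$. Finally, it is clear that $R(L)=1$.
\end{proof}

Suppose now that $w\ge2$. Let $L_\lo\subset L_-$ be the sum of the Jordan
components of scale at most $-w-2$, and let $L_\hi\subset L_+$ be the sum of those
of scale at least $2w+2$. The other scales lie among $3w+3\le5w$ consecutive
integers. By the minimality of $w$,
\begin{equation}\label{E:nu}
\nu:=\rank L_\lo+\rank L_\hi\ \ge\ n-5(\mu-1).
\end{equation}

\begin{lemma}\label{L:orbit}
Let $w\ge2$ and $N\in\cL$, and let $H$ be the stabilizer of $\Lambda(N)$ in $K$.
Then the orbit $HN$ has at least $k(N)^\nu$ elements.
\end{lemma}

\begin{proof}
Write $N$ as in Lemma \ref{L:shape}, and put $w'=\lfloor w/2\rfloor$ and
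$w''=\lceil w/2\rceil$. The scales of $L_0$ and $N_0$ lie in $[0,w]$, and
$N_0\subset\Lambda(L_0)\subset p^{-w'}L_0\cap L_0^\sharp$. Using \eqref{E:Lambda},
we get
\begin{equation}\label{E:incl1}
\Lambda(N_0)\subset\Lambda(N_0)^\sharp\subset p^{-w}L_0,\qquad
\Lambda(N_0)\subset p^{-w'}L_0^\sharp,\qquad
\Lambda(N_0)^\sharp\subset p^{-w''}L_0^\sharp .
\end{equation}
The definitions of $L_\hi$ and $L_\lo$ give
\begin{equation}\label{E:incl2}
L_\hi\subset p^{w+1}\Lambda(L_\hi),\qquad
L_\lo^\sharp\subset p^{w'+1}\Lambda(L_\lo),\qquad
L_\lo^\sharp\subset p^{w''+1}\Lambda(L_\lo)^\sharp .
\end{equation}

Let $\alpha$ belong to $\Hom(L_0,L_\hi)$ (first type) or to
$\Hom(L_0^\sharp,L_\lo^\sharp)$ (second type). Extend it by zero on the orthogonal
complement of $L_0$, let $\alpha^*$ be its adjoint, and put $A=\alpha-\alpha^*$.
We claim that
\begin{equation}\label{E:A}
AL\subset L,\qquad A^2L\subset p^{w+2}L,\qquad A\Lambda(N)\subset p\Lambda(N).
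\end{equation}
For the first type we have
$\alpha^*L_\hi\subset p^{2w+2}L_0^\sharp\subset p^{w+2}L_0$. For the second type
we have $\alpha^*L_\lo\subset L_0$ and
$\alpha L_0\subset L_\lo^\sharp\subset p^{w+2}L_\lo$. Since
$A^2=-\alpha\alpha^*-\alpha^*\alpha$, the first two inclusions follow. Let $J$ be
$L_\hi$ or $L_\lo$, according to the type. By \eqref{E:incl1} and \eqref{E:incl2},
\[
\alpha\Lambda(N_0)\subset p\Lambda(J)\quad\text{and}\quad
\alpha\Lambda(N_0)^\sharp\subset p\Lambda(J)^\sharp .
\]
The second of these says that $\alpha^*\Lambda(J)\subset p\Lambda(N_0)$, and the
claim is proved. As $A$ is skew, the first two inclusions in \eqref{E:A} also hold
for $L^\sharp$.

Consider the Cayley transform
\[
\kappa_\alpha=(1+A/2)(1-A/2)^{-1}=1+A+\sum_{j\ge2}2^{1-j}A^j .
\]
Even for $p=2$, the $j$-th term of the sum maps $L$ into
$p^{w\lfloor j/2\rfloor}L$, does the same for $L^\sharp$, and maps $\Lambda(N)$
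into itself. So the series converges to an isometry with inverse
$\kappa_{-\alpha}$, we have $\kappa_\alpha\in H$, and $\kappa_\alpha\equiv1+A$
modulo $p^w$ on both $L$ and $L^\sharp$.

Put $P=N+L$ and $P'=N^\sharp+L^\sharp$. Then $[P:L]=[P':L^\sharp]=k(N)$. Also
$p^wP\subset L$, and $p^wP'\subset L^\sharp$ because
$p^wN_0^\sharp\subset N_0\subset L_0^\sharp$. Hence
\[
\kappa_\alpha P=L+\{x+\alpha x:x\in N_0\},\qquad
\kappa_\alpha P'=L^\sharp+\{x+\alpha x:x\in N_0^\sharp\}.
\]
For $\alpha$ of the first type, $\kappa_\alpha P$ determines $\alpha$ modulo
$\Hom(L_0+N_0,L_\hi)$, so it takes at least $k(N)^{\rank L_\hi}$ values. For
$\alpha$ of the second type, $\kappa_\alpha P'$ likewise takes at least
$k(N)^{\rank L_\lo}$ values, while $\kappa_\alpha P=P$ because
$\alpha N_0\subset L_\lo^\sharp\subset L$. So the $H$-orbit of the pair $(P,P')$
has at least $k(N)^\nu$ elements. This pair is an equivariant function of $N$.
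\end{proof}

We return to global notation. Let $f_p$ be the average over $K_p$ of the function
$f$ of Proposition \ref{P:test}, and let
\[
R_p(y)=\int_{(yL_p)^g}f_p\qquad(y\in G(\Q_p)).
\]
This function is compactly supported and bi-invariant under $K_p$. With $K_p$ of
volume $1$, it defines an operator on $\cH$:
\begin{equation}\label{E:T}
T_p\varphi(x)=\int_{G(\Q_p)}R_p(y)\varphi(xy)\,dy
=\sum_{N\in\cG}R(N)\int_{K_p}\varphi(x\kappa N)\,d\kappa .
\end{equation}
In the last expression $N$ stands for the global lattice that has completion $N$
at $p$ and agrees with $L$ elsewhere. If $w\le1$, then $T_p=1$. In particular
$T_p=1$ whenever $L_p$ is unimodular.

\begin{proposition}\label{P:local}
The kernel of $T_p$ is $\varepsilon_p$-flat, where
$\varepsilon_p^2=C_1\,p^{-m(n-9\mu)}$.
\end{proposition}

\begin{proof}
We may assume $w\ge2$. Let $\varphi\in\cH$, $x\in G(\A_f)$ and $N\in\cL$. Partition
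the orbit $K_pN$ according to the value of $\Lambda$. Each part is a translate of
$HN$, so it has at least $k(N)^\nu$ elements by Lemma \ref{L:orbit}. As
$\kappa N$ runs over one part, the global lattices $x\kappa N$ all give the same
global lattice $\Lambda_*$ when we apply $\Lambda$ at $p$. Any isometry between
two of them lies in $\Or(\Lambda_*)$. By Lemma \ref{L:trace}, at most
$C_1/|\Or(M)|$ of them are in the class of a given lattice $M$. So the sum of
$|\varphi|^2$ over one part is at most $C_1\|\varphi\|^2$, and by the
Cauchy--Schwarz inequality
\[
\int_{K_p}|\varphi(x\kappa N)|\,d\kappa\le C_1^{1/2}\,k(N)^{-\nu/2}\,\|\varphi\| .
\]

Next we count the $N\in\cL$ with $k(N)=p^i$. The lattice $N_0+L_0$ contains both
$L_0$ and $N_0$ with index $p^i$. A lattice of rank at most $\mu+1$ has fewer than
$p^{\mu+1}$ sublattices of index $p$, and the same number of superlattices of
index $p$. So there are at most $p^{2(\mu+1)i}$ such $N$.

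By \eqref{E:nu} we have $\nu/2-2(\mu+1)\ge(n-9\mu)/2\ge1$. If $T_p\varphi=0$, then
\eqref{E:T} and Proposition \ref{P:test} give
\[
|\varphi(x)|\le C_1^{1/2}\|\varphi\|\sum_{i>m}p^{-i(n-9\mu)/2}
\le C_1^{1/2}p^{-m(n-9\mu)/2}\|\varphi\| . \qedhere
\]
\end{proof}

\section{The singular spectrum}\label{S:singular}

For an unramified representation $\pi_p$ of an orthogonal, symplectic or general
linear group, let $\Sat(\pi_p)$ be the multiset of eigenvalues of its Satake
parameter in the standard representation. Let $[d]$ denote the string
$\{p^{(d-1)/2},p^{(d-3)/2},\dots,p^{(1-d)/2}\}$.

\begin{definition}
An irreducible subrepresentation $\pi\subset\cA$ is {\em regular} if, for almost
all $p$, every element of $\Sat(\pi_p)$ has absolute value at most $p^{g-n/2-1}$.
Otherwise it is {\em singular}. We write $\cH_\sing$ for the space of $K$-fixed
vectors in the sum of the singular subrepresentations.
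\end{definition}

We shall show that singular representations are twists of theta lifts from small
symplectic groups. This line of argument is due to Bergeron, Millson and M{\oe}glin
\cite{BMM}, who use Arthur's classification. We use the following four results
instead. None of them depends on the trace formula.

\medskip\noindent
(A) (Rallis \cite{Ra82}, \cite{Ra84}; Kudla \cite{Ku}.) Let $\pi\subset\cA$ be
irreducible. The first non-zero theta lift of $\pi$ to a group $\Sp_{2j}$ occurs
for some $j\le n$ and is cuspidal. If the lift to any $\Sp_{2j}$ is non-zero, then
for almost all $p$ the local lift $\sigma_p$ of $\pi_p$ is unramified, and
\[
\begin{aligned}
\Sat(\pi_p)&=\Sat(\sigma_p)\cup[n-2j-1]&&\text{if }2j<n,\\
\Sat(\sigma_p)&=\Sat(\pi_p)\cup[2j+1-n]&&\text{if }2j\ge n .
\end{aligned}
\]

\medskip\noindent
(B) (Barbasch--Moy \cite{BaM}; Mui\'c--Tadi\'c \cite{MT}.) Let $p$ be odd. If
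$\pi_p$ is an irreducible unitary unramified representation of the split group
$\Or_n(\Q_p)$, then $\Sat(\pi_p)$ is a union of strings $\pm[d]$ with $d$ odd and
of pairs of strings $z[d]\cup z^{-1}[d]$ with $p^{-1}<|z|<p$.

\medskip\noindent
(C) (Cai--Friedberg--Kaplan \cite{CFK}.) Let $\sigma$ be an irreducible cuspidal
representation of $\Sp_{2j}(\A)$. There are finitely many unitary cuspidal
representations $\tau_i$ of general linear groups, and real numbers $s_i$, such that
$\Sat(\sigma_p)=\bigcup_ip^{s_i}\Sat(\tau_{i,p})$ for almost all $p$. By Jacquet
and Shalika \cite{JS}, the elements of $\Sat(\tau_{i,p})$ have absolute value
strictly between $p^{-1/2}$ and $p^{1/2}$.

\medskip\noindent
(D) (M{\oe}glin \cite{Moe}; Ginzburg--Jiang--Soudry \cite[Theorem 1.1(1)]{GJS}.)
Let $\pi\subset\cA$ be irreducible and let $\chi$ be a Hecke character with
$\chi^2=1$. Suppose that the partial standard $L$-function
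$L^S(s,\pi\times\chi)$ has a pole at $s=n/2-r>1$, where $r\ge 0$ is an integer,
and is holomorphic to the right of it. Then there is an automorphic character
$\eta$ of $G(\A)$ with $\eta^2=1$ such that $\pi\otimes\eta$ has a non-zero theta
lift to $\Sp_{2r}$.

\begin{proposition}\label{P:lift}
If $\pi$ is singular, then a twist of $\pi$ by an automorphic character of order
at most $2$ has a non-zero theta lift to $\Sp_{2r}$ for some $r\le n-1-g$.
\end{proposition}

\begin{proof}
Throughout the proof $p$ lies outside a sufficiently large finite set $S$. Put
$u=n/4+1/2$. By \eqref{E:param} we have $g-n/2-1\ge u+1$. In (B), a string of
length at most $n/2$ has no element of absolute value greater than $p^u$. There is
room for at most one longer string, and it has the form $\pm[d]$ with $d$ odd. So
the elements of $\Sat(\pi_p)$ of absolute value greater than $p^u$, if there are
any, are
\begin{equation}\label{E:string}
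\epsilon_p\,p^j\qquad(j\in\Z,\ u<j\le e_p),
\end{equation}
each occurring once, for a sign $\epsilon_p$ and an integer $e_p\le n/2-1$.

Apply (C) to an irreducible summand of the first non-zero lift of $\pi$. By (A),
after adding trivial characters to the list of the $\tau_i$ if necessary, we get
\begin{equation}\label{E:union}
\Sat(\pi_p)\cup[d]=\bigcup_ip^{s_i}\Sat(\tau_{i,p}),
\end{equation}
where $d$ is odd or zero and does not depend on $p$.

Suppose that $s_i\ge u+1/2$. For $z\in p^{s_i}\Sat(\tau_{i,p})$, the number
$\log_p|z|$ is greater than $u$, so it is an integer by \eqref{E:string} and
\eqref{E:union}. These integers differ from $s_i$ by less than $1/2$, so they are
all equal. Their mean is $s_i$, because $\tau_i$ has unitary central character.
Hence they all equal $s_i$. It follows that, for every integer $j\ge u+1$, the
elements of absolute value $p^j$ in \eqref{E:union} are exactly those coming from
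the $\tau_i$ with $s_i=j$. In particular their number is independent of $p$.

As $\pi$ is singular, $e_p\ge g-n/2$ for some $p\notin S$. Therefore $e_p$ equals
a fixed integer $e\ge g-n/2$ for all $p\notin S$. Multiplying together the elements
of absolute value $p^e$ in \eqref{E:union}, we find $\epsilon_p=\chi(p)$, where
$\chi$ is the product of the central characters of the $\tau_i$ with $s_i=e$. So
$\chi^2=1$. All other elements of $\Sat(\pi_p)$ have absolute value at most
$p^{e-1}$. Thus $L^S(s,\pi\times\chi)$ is $\zeta^S(s-e)$ times an Euler product
that converges absolutely for $\operatorname{Re}s>e$. Its rightmost pole is at
$s=e+1$, and (D) applies with $r=n/2-1-e\le n-1-g$.
\end{proof}

Theta lifts from small groups have small rank in the sense of Howe \cite{Ho}. We
now use this at the prime $2$, where $L$ may be arbitrarily ramified.

\begin{proposition}\label{P:singular}
The space $\cH_\sing$ is $\varepsilon_0$-flat, where
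$\varepsilon_0^2=C_2\,2^{\,n/4-(n/4-\mu)^2}$.
\end{proposition}

\begin{proof}
Put $q=n/4$, and let $X\subset V_2$ be a totally isotropic subspace of dimension
$2q$. Choose a basis $x_1,\dots,x_{2q}$ of $X\cap L_2$ and integers
$t_1\le\dots\le t_{2q}$ such that the $2^{-t_i}x_i$ form a basis of
$X\cap L_2^\sharp$. Let $U\subset G(\Q_2)$ be the abelian group of the maps
\[
v\longmapsto v+\sum_{i,j}a_{ij}(v,x_j)\,x_i ,
\]
where $(a_{ij})$ is a skew matrix. Its characters are
\[
\psi_\beta(a)=\psi_2\Bigl(\sum_{i<j}a_{ij}\beta_{ij}\Bigr),
\]
with $\beta$ a skew matrix.

Let $W$ be a symplectic space of dimension $2r$. The Weil representation of
$G(\Q_2)\times\Sp(W)$ can be realized on Schwartz functions on $\Hom(X,W)$. In
this model $U$ acts, at a point $\xi$, through the character $\psi_\beta$, where
$\beta$ is a fixed multiple of the pull-back of the symplectic form by $\xi$. This
$\beta$ has rank at most $2r$. Characters of order $2$ are trivial on the divisible
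group $U$, and $2(n-1-g)<\mu$. By Proposition \ref{P:lift}, any character of a
compact open subgroup of $U$ that occurs in a singular representation is therefore
the restriction of some $\psi_\beta$ with $\rank\beta\le\mu$.

The map $v\mapsto((v,x_j))_j$ sends $L_2$ onto $\bigoplus_j2^{t_j}\Z_2$. Hence
$U_0=U\cap K_2$ is given by the conditions $a_{ij}\in2^{-t_i}\Z_2$ for $i<j$. Let
$U_1$ be given by $a_{ij}\in2^{-t_i-1}\Z_2$ for $i<j$, and put
$\overline U=U_1/U_0$. The character $\psi_\beta$ is trivial on $U_0$ if and only
if the numbers $2^{-t_i}\beta_{ij}$ with $i<j$ are integral, and the residues
$b_{ij}\in\F_2$ of these numbers parametrize the characters of $\overline U$. If
$\rank\beta\le\mu$, then the square matrix $(b_{ij})_{i\le q<j}$ has rank at most
$\mu$. Let $B$ be the set of characters of $\overline U$ with this last property.
Choosing $\mu$ rows that span the row space, we see that
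\[
|B|/|\overline U|\le 2^{q}\,2^{-(q-\mu)^2}.
\]

Now let $\varphi\in\cH_\sing$ and $x\in G(\A_f)$. The Fourier transform of the
function $u\mapsto\varphi(xu)$ on $\overline U$ is supported in $B$. By the
Cauchy--Schwarz inequality and Parseval's identity,
\[
|\varphi(x)|^2\le\frac{|B|}{|\overline U|}\sum_{u\in\overline U}|\varphi(xuL)|^2 .
\]
The lattices $xuL$ are distinct, and each of them contains twice any other,
because $2U_1L_2\subset L_2$. So \eqref{E:family} applies with $b=2$.
\end{proof}

\section{The theta series and the doubled form}\label{S:theta}

Let $V^-$ be $V$ with the opposite form, and let $\iota$ be the embedding of
$G\times G$ in the split group $\Or(V\perp V^-)$. Let $\Theta(y,\xi;f)$ be the
theta kernel on $G(\A)\times\Sp_{2j}(\A)$ attached to a Schwartz function $f$ on
$V(\A)^j$. The Weil representation of $\Or(V\perp V^-)\times\Sp_{2j}$ is spanned by
tensors $\mathbf f=f\otimes\overline{f'}$, with theta kernel
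\[
\Theta(\iota(y,x),\xi;\mathbf f)=\Theta(y,\xi;f)\,\overline{\Theta(x,\xi;f')}.
\]
The regularized theta integral of Kudla and Rallis \cite{KR} has the form
\begin{equation}\label{E:I}
I_j(s,\mathbf f)=c_j(s)\int_{\Sp_{2j}(\Q)\backslash\Sp_{2j}(\A)}
(z_j\Theta)(\,\cdot\,,\xi;\mathbf f)\,E_j(\xi,s)\,d\xi .
\end{equation}
Here $c_j$ is a meromorphic function, $E_j$ is an auxiliary Eisenstein series, and
$z_j$ is a differential operator in the variable $\xi$ that makes the kernel
rapidly decreasing.

For $j=g$, the tensor $\mathbf f$ also defines a standard section $\Phi_s$ of the
degenerate principal series of $\Or(V\perp V^-)$. At $s_0=g-(n-1)/2$ it satisfies
\begin{equation}\label{E:section}
\Phi_{s_0}(\iota(y,1))=\int_{V(\A)^g}f(y^{-1}X)\,\overline{f'(X)}\,dX .
\end{equation}
Let $E(s,\mathbf f)$ be the Siegel Eisenstein series of $\Phi_s$. Since
$n/2\le g\le n-2$, we are in the second term range of the Siegel--Weil formula, and
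we shall use that formula in the following form.

\begin{theorem}[Gan--Qiu--Takeda]\label{T:GQT}
Let $r=n-1-g$. The constant term of the Laurent expansion of $E(s,\mathbf f)$ at
$s_0$ is a linear combination of a Laurent coefficient of $I_g(s,\mathbf f)$ and
of Laurent coefficients of finitely many integrals $I_r(s,\mathbf f_i)$.
\end{theorem}

Indeed, \cite[Theorem 1.1(ii)]{GQT} gives this modulo residues at $s_0$ of other
Siegel Eisenstein series $E(s,\mathbf f')$. The first term identity, recalled in
the introduction of \cite{GQT}, expresses those residues as Laurent coefficients
of integrals $I_r$.

Let $T$ be the product of the commuting operators $T_p$, almost all of which are
the identity.

\begin{proposition}\label{P:global}
If $\varphi\in\cH$ and $\theta(\varphi)=0$, then $T\varphi\in\cH_\sing$.
\end{proposition}

\begin{proof}
Let $\pi$ be regular and $\varphi'\in\pi^K$. We must show that
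$\langle T\varphi,\varphi'\rangle=0$. Let $S$ be a finite set of primes containing
$2$, such that for $p\notin S$ we have $L_p=\Z_p^n$ and the bound in the definition
of regularity holds. Let $f$ be the product of the Gaussian at infinity and the
characteristic functions of the $L_p^g$. Let $f'$ be obtained from $f$ by replacing
its factor at each $p\in S$ by the function $f_p$ of Section \ref{S:local}. Put
$\mathbf f=f\otimes\overline{f'}$. For an automorphic form $F$ on
$\Or(V\perp V^-)$ write
\[
\ell(F)=\iint F(\iota(y,x))\,\varphi(y)\,\overline{\varphi'(x)}\,dy\,dx ,
\]
where both variables run over the compact space $G(\Q)\backslash G(\A)$.

We first apply $\ell$ to the theta integrals. The function
$\xi\mapsto\int\Theta(y,\xi;f)\varphi(y)\,dy$ is the adelic form of
$\theta(\varphi)$. It vanishes on $\Sp_{2g}(\R)$, and hence everywhere by strong
approximation. Since $z_g$ acts on $\xi$ alone, \eqref{E:I} gives
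$\ell(I_g(s,\mathbf f))=0$ for all $s$. Next let $r=n-1-g$. By (A), a non-zero
lift to $\Sp_{2r}$ would force $p^{n/2-1-r}=p^{g-n/2}$ to belong to $\Sat(\pi_p)$
for almost all $p$. So the regular representations $\pi$ and $\overline\pi$ have no
such lift, and $\ell(I_r(s,\mathbf f_i))=0$ for all $s$ and all $\mathbf f_i$. By
Theorem \ref{T:GQT}, the constant term of $\ell(E(s,\mathbf f))$ at $s_0$ is zero.

We now compute this term by the doubling method (\cite[Part A]{GPSR}, \cite{LR}).
For $\operatorname{Re}s$ large, and up to a positive constant,
\[
\ell(E(s,\mathbf f))=\int_{G(\A)}\Phi_s(\iota(y,1))\,
\langle\varphi(\,\cdot\,y),\varphi'\rangle\,dy .
\]
The primes outside $S$ contribute the factor
\[
L^S(s+\tfrac12,\pi)\prod_{j=0}^{n/2-1}\zeta^S(2s+2j+1)^{-1}.
\]
As $\pi$ is regular, the Euler product of $L^S(\,\cdot\,,\pi)$ converges absolutely
to the right of $g-n/2$. Since $s_0+\frac12=g-n/2+1$, the factor is holomorphic and
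non-zero at $s_0$.

At $p\in S$, formula \eqref{E:section} shows that $\Phi_{s_0,p}(\iota(y,1))$ is a
positive multiple of $R_p(y)$. The section is standard, so
$y\mapsto\Phi_{s,p}(\iota(y,1))$ has the same compact support for every $s$. At
infinity the group is compact and the Gaussian is invariant. So the remaining
integral over $G(\R)\times\prod_{p\in S}G(\Q_p)$ is entire in $s$, and by
\eqref{E:T} its value at $s_0$ is a non-zero multiple of
$\langle T\varphi,\varphi'\rangle$. Hence $\langle T\varphi,\varphi'\rangle=0$.
\end{proof}

\begin{theorem}\label{T:flat}
Under the hypotheses \eqref{E:param}, the kernel of $\theta$ is
$\varepsilon$-flat, where
\[
\varepsilon^2=2C_1\,2^{-m(n-9\mu)}+C_2\,2^{\,n/4-(n/4-\mu)^2}.
\]
\end{theorem}

\begin{proof}
Let $P_0$ be the orthogonal projection onto $\cH_\sing$, and let $P_p$ be the one
onto $\ker T_p$. The operator $T_p$ and its adjoint are convolutions on $G(\Q_p)$.
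So $P_0$ commutes with all $T_p$ and $P_p$, and $P_p$ commutes with $T_{p'}$ and
$P_{p'}$ for $p'\ne p$.

Let $\theta(\varphi)=0$ and put $\varphi_1=(1-P_0)\prod_p(1-P_p)\varphi$. Since
$T_p(1-P_p)=T_p$, Proposition \ref{P:global} gives $T\varphi_1=0$. Each $T_p$ is
injective on the range of $1-P_p$, and the other factors of $T$ preserve that
range. Removing the factors one at a time, we get $\varphi_1=0$. Thus
\[
\ker\theta\subset\cH_\sing+\sum_p\ker T_p .
\]
We conclude by Lemma \ref{L:sum} and Propositions \ref{P:local} and
\ref{P:singular}, using $\sum_pp^{-s}\le2^{1-s}$ for $s\ge2$.
\end{proof}

\section{Isometry}\label{S:isometry}

We now drop the hypotheses \eqref{E:param}.

\begin{theorem}\label{T:relations}
For every $\lambda>17/18$ there are constants $c>0$ and $n_0$ with the following
property. Let $n\ge n_0$ and $g\ge\lambda n$, and let $L_1,\dots,L_h$ be pairwise
non-isometric integral lattices of rank $n$ in one genus. If
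$\sum_ic_i\,\theta^{(g)}_{L_i}=0$ with $c_i\in\C$, then
\[
\max_i|c_i|^2\le e^{-cn^2}\sum_i|c_i|^2 .
\]
\end{theorem}

\begin{proof}
We may assume $\lambda<1$. Choose $0<\beta<1/9$ and $\delta>0$ with
$1-\beta/2+\delta<\lambda$. Let $n'$ be the multiple of $8$ with
$n+3\le n'\le n+10$, and put
\[
\mu=2\lfloor\beta n'/2\rfloor,\qquad m=\lfloor\delta n'\rfloor,\qquad
g'=n'-\mu/2+m .
\]
For large $n$, the integers $n',\mu,m,g'$ satisfy \eqref{E:param}, and $g'\le g$.

By the Hasse--Minkowski theorem, the $L_i$ lie in one rational space, and that
space embeds isometrically in $\Q^{n'}$, since the codimension is at least $3$. Let
$J$ be an integral lattice spanning its orthogonal complement. The lattices
$L_i\perp J$ belong to one genus in $\Q^{n'}$. They are pairwise non-isometric, by
the uniqueness of the splitting of a definite lattice into indecomposables
\cite[105:1]{OM}. Theta series multiply under orthogonal sums, so
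$\sum_ic_i\,\theta^{(g')}_{L_i\perp J}=0$.

Define $\varphi$ to be $c_i\,|\Or(L_i\perp J)|$ on the class of $L_i\perp J$, and
zero on the other classes. Then $\theta(\varphi)=0$. By Theorem \ref{T:flat} and
Lemma \ref{L:trace}, both applied in rank $n'$,
\[
|c_i|^2\le|\varphi(L_i\perp J)|^2\le\varepsilon^2\|\varphi\|^2
\le\varepsilon^2C_1\sum_j|c_j|^2 .
\]
Here $\log C_1$ and $\log C_2$ are $O(n\log n)$, whereas $m(n'-9\mu)$ and
$(n'/4-\mu)^2$ are bounded below by positive multiples of $n^2$. So
$\varepsilon^2C_1\le e^{-cn^2}$ for a suitable $c>0$ and all large $n$.
\end{proof}

\begin{corollary}\label{C:span}
Let $n$, $g$ and $c$ be as in Theorem \ref{T:relations}, and consider a genus of
rank $n$ with $h$ classes.
\begin{enumerate}
\item The theta series of degree $g$ of any set of fewer than $e^{cn^2}$ classes
are linearly independent.
\item The theta series of degree $g$ of all the classes span a space of dimension
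at least $(1-e^{-cn^2})h$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first assertion is immediate. For the second, the theorem says that the
diagonal entries of the orthogonal projection of $\C^h$ onto the space of relations
are at most $e^{-cn^2}$. The dimension of that space is the trace of the
projection.
\end{proof}

\begin{theorem}\label{T:main}
Let $\lambda>17/18$. If $n$ is sufficiently large and $g\ge\lambda n$, then any two
$g$-isospectral positive definite lattices of rank $n$ are isometric.
\end{theorem}

\begin{proof}
Suppose not. By Lemma \ref{L:integral} there is a counterexample $L,L'$ consisting
of integral lattices, and by Proposition \ref{P:genus} they lie in the same genus.
The relation $\theta_L^{(g)}-\theta_{L'}^{(g)}=0$ contradicts Corollary
\ref{C:span}(1) as soon as $e^{cn^2}>2$.
\end{proof}

The threshold for $n$ is effective but large. For $\lambda=0.95$, the choice
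$\beta=0.105$ and $\delta=0.002$ in the proof of Theorem \ref{T:relations} shows
that $n\ge10^7$ is enough.

\begin{thebibliography}{99}

\bibitem{BaM} D.~Barbasch and A.~Moy, \emph{Unitary spherical spectrum for
$p$-adic classical groups}, Acta Appl. Math. \textbf{44} (1996), 3--37.

\bibitem{BMM} N.~Bergeron, J.~Millson and C.~M{\oe}glin, \emph{Hodge type theorems
for arithmetic manifolds associated to orthogonal groups}, Int. Math. Res. Not.
(2017); arXiv:1110.3049.

\bibitem{Bo} S.~B\"ocherer, \emph{\"Uber den Kern der Thetaliftung}, Abh. Math.
Sem. Univ. Hamburg \textbf{60} (1990), 209--223.

\bibitem{BM} J.~Bureau and J.~Morales, \emph{Isospectral definite ternary
$\F_q[t]$-lattices}, arXiv:0905.3779.

\bibitem{CFK} Y.~Cai, S.~Friedberg and E.~Kaplan, \emph{Doubling constructions:
global functoriality for symplectic and general spin groups}, Invent. Math.
\textbf{238} (2024); arXiv:1802.02637.

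\bibitem{Con} J.~H. Conway, \emph{The Sensual (Quadratic) Form}, Carus Math.
Monographs 26, Math. Assoc. America, 1997.

\bibitem{CS} J.~H. Conway and N.~J.~A. Sloane, \emph{Four-dimensional lattices
with the same theta series}, Int. Math. Res. Not. (1992), 93--96.

\bibitem{DGS} P.~Delsarte, J.-M. Goethals and J.~J. Seidel, \emph{Spherical codes
and designs}, Geom. Dedicata \textbf{6} (1977), 363--388.

\bibitem{GQT} W.~T. Gan, Y.~Qiu and S.~Takeda, \emph{The regularized Siegel--Weil
formula (the second term identity) and the Rallis inner product formula}, Invent.
Math. \textbf{198} (2014), 739--831; arXiv:1207.4709.

\bibitem{GPSR} S.~Gelbart, I.~Piatetski-Shapiro and S.~Rallis, \emph{Explicit
Constructions of Automorphic $L$-Functions}, Lecture Notes in Math. 1254,
Springer, 1987.

\bibitem{GJS} D.~Ginzburg, D.~Jiang and D.~Soudry, \emph{Poles of $L$-functions
and theta liftings for orthogonal groups}, J. Inst. Math. Jussieu \textbf{8}
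(2009), 693--741.

\bibitem{Ho} R.~Howe, \emph{On a notion of rank for unitary representations of the
classical groups}, Harmonic Analysis and Group Representations, Liguori, Naples,
1982, 223--331.

\bibitem{JS} H.~Jacquet and J.~A. Shalika, \emph{On Euler products and the
classification of automorphic representations I}, Amer. J. Math. \textbf{103}
(1981), 499--558.

\bibitem{Kit} Y.~Kitaoka, \emph{Representations of quadratic forms and their
application to Selberg's zeta functions}, Nagoya Math. J. \textbf{63} (1976),
153--162.

\bibitem{Kn61} M.~Kneser, \emph{Darstellungsmasse indefiniter quadratischer
Formen}, Math. Z. \textbf{77} (1961), 188--194.

\bibitem{Kn67} M.~Kneser, \emph{Lineare Relationen zwischen Darstellungsanzahlen
quadratischer Formen}, Math. Ann. \textbf{168} (1967), 31--39.

\bibitem{Ku} S.~S. Kudla, \emph{On the local theta-correspondence}, Invent. Math.
\textbf{83} (1986), 229--255.

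\bibitem{KR} S.~S. Kudla and S.~Rallis, \emph{A regularized Siegel--Weil formula:
the first term identity}, Ann. of Math. \textbf{140} (1994), 1--80.

\bibitem{LR} E.~Lapid and S.~Rallis, \emph{On the local factors of representations
of classical groups}, Automorphic Representations, $L$-Functions and Applications,
de Gruyter, 2005, 309--359.

\bibitem{Moe} C.~M{\oe}glin, \emph{Non nullit\'e de certains rel\^evements par
s\'eries th\'eta}, J. Lie Theory \textbf{7} (1997), 201--229.

\bibitem{MT} G.~Mui\'c and M.~Tadi\'c, \emph{Unramified unitary duals for split
classical $p$-adic groups; the topology and isolated representations}, On Certain
$L$-Functions, Clay Math. Proc. 13, Amer. Math. Soc., 2011, 375--438.

\bibitem{Mu} M.~K.-H. M\"uller, \emph{Linear independence of theta series of
positive-definite even unimodular lattices}, arXiv:2602.14746.

\bibitem{OM} O.~T. O'Meara, \emph{Introduction to Quadratic Forms}, Springer, 1963.

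\bibitem{Ra82} S.~Rallis, \emph{Langlands' functoriality and the Weil
representation}, Amer. J. Math. \textbf{104} (1982), 469--515.

\bibitem{Ra84} S.~Rallis, \emph{On the Howe duality conjecture}, Compositio Math.
\textbf{51} (1984), 333--399.

\bibitem{Sch90} A.~Schiemann, \emph{Ein Beispiel positiv definiter quadratischer
Formen der Dimension $4$ mit gleichen Darstellungszahlen}, Arch. Math. \textbf{54}
(1990), 372--375.

\bibitem{Sch97} A.~Schiemann, \emph{Ternary positive definite quadratic forms are
determined by their theta series}, Math. Ann. \textbf{308} (1997), 507--517.

\bibitem{Wat} G.~L. Watson, \emph{Transformations of a quadratic form which do not
increase the class-number}, Proc. London Math. Soc. (3) \textbf{12} (1962),
577--587.

\bibitem{Witt} E.~Witt, \emph{Eine Identit\"at zwischen Modulformen zweiten
Grades}, Abh. Math. Sem. Univ. Hamburg \textbf{14} (1941), 323--337.

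\bibitem{Wol} S.~Wolpert, \emph{The eigenvalue spectrum as moduli for flat tori},
Trans. Amer. Math. Soc. \textbf{244} (1978), 313--321.

\end{thebibliography}

\end{document}
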